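# The Φ⁴ Equation on Spaces of Spectral Dimension Below Four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct stationary continuum limits of the singular SPDE
$$\partial_t u=\mathcal Lu-\lambda u^3-(m-\mathfrak c)u+\sqrt2\,\xi ,$$
where $\xi$ is space-time white noise and $\mathcal L$ is a local Laplacian on a space that need not have a group structure, tangent spaces or Taylor expansions. We assume only volume bounds and standard consequences of sub-Gaussian heat kernel estimates, with spectral dimension in $[2,4)$. This is the entire singular subcritical regime. For every $\lambda>0$ and $m\in\mathbb R$, a counterterm $\mathfrak c$ makes the discretised equations tight, and every limit is non-Gaussian with quartic tail bounds. Examples include Grushin operators and products of Sierpiński gaskets whose dimensions accumulate at four. Above dimension four, limits with bounded susceptibility have Gaussian marginals. This covers compact quotients of all non-abelian Carnot groups except the first Heisenberg group.

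*Keywords:* singular SPDEs, stochastic quantisation, hypoelliptic operators, fractals, lace expansion.

*2020 MSC:* 60H17, 81T08 (Primary); 35H10, 28A80 (Secondary).

## 1 Introduction

General solution theories for singular SPDEs, beginning with regularity structures [Hai14], compare a solution with its Taylor expansions. They therefore need a good local model of the underlying space. Mayorcas and Singh [MS23] showed that this model may be any homogeneous Lie group, and asked whether general Hörmander operators and sub-Riemannian manifolds can be reached. Behind that question lies a more basic one: which features of the geometry does renormalisation need?

We study this question for stationary solutions of the $\Phi^4$ equation
$$\partial_t u=\mathcal Lu-\lambda u^3-(m-\mathfrak c)u+\sqrt2\,\xi \tag{1.1}$$
with space-time white noise. Under standard heat kernel hypotheses, a single number decides the matter. Suppose that small balls of radius $r$ have volume at least of order $r^Q$, and that diffusion crosses them in time $r^w$. Then (1.1) can be renormalised whenever the *spectral dimension* $2Q/w$ is less than four.

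We regularise by replacing the space with a finite weighted graph $X$ of mesh $\varepsilon$, with measure $\mu$, Laplacian $\mathcal L$ and Dirichlet form $\mathcal E$ (see Section 2). Equation (1.1) is then a system of SDEs, reversible for the probability measure on $\mathbb R^X$ proportional to
$$\exp\Big(-\tfrac12\mathcal E(\phi)-\int\Big[\tfrac\lambda4\phi^4+\tfrac12(m-\mathfrak c)\phi^2\Big]d\mu\Big)\,d\phi . \tag{1.2}$$
We write $\langle\cdot\rangle$ for its expectation and $\phi(f)=\int f\phi\,d\mu$.

**Theorem 1.1.** *Let $w\le Q<2w$ and $\lambda>0$. There are $\varepsilon_0,m_0>0$ such that every graph satisfying Assumption 2.1 with $\varepsilon\le\varepsilon_0$ carries a function $\mathfrak c:X\to\mathbb R$ for which the following hold for all $m\in\mathbb R$.*

1. *For all $f$, $\ \langle e^{\phi(f)}\rangle\le\exp\big(C\|f\|_1(1+\|f\|_\infty^{1/3})\big)$.*
2. *For all $f\ge0$, $\ \langle\phi(f)^2\rangle\ge C^{-1}\int f\,(1-\mathcal L)^{-1}f\,d\mu$.*
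3. *One has $\max_x\int\langle\phi_x\phi_y\rangle\,d\mu(y)\le C'$, and the spectral gap of (1.1) is at least $1/C'$.*

*Here $\varepsilon_0$ and $m_0$ depend only on $\lambda$ and the constants in Assumption 2.1. The constants $C,C'$ depend in addition on $m$. If $m<m_0$, then $C'$ also depends on an upper bound for $\mu(X)$.*

To pass to the limit, let $(\mathbb X,d)$ be a proper metric space with a Radon measure $\mu$. Let $X_n\subset\mathbb X$ be weighted graphs with the induced metric, with meshes $\varepsilon_n\to0$, and with measures $\mu_n\to\mu$ vaguely.

**Theorem 1.2.** *Suppose that the $X_n$ satisfy Assumption 2.1 with the same constants, and that $Q<2w$. Fix $\lambda>0$ and $m\in\mathbb R$, and let $u_n$ be the stationary solution of (1.1) on $X_n$ with the counterterm of Theorem 1.1. Every subsequence has a further subsequence along which the processes $t\mapsto\int fu_n(t)\,d\mu_n$, $f\in C_c(\mathbb X)$, converge jointly in law, locally uniformly in time. Every such limit $u$ has the following properties.*

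1. *It is stationary, reversible and continuous in time.*
2. *If $f\ge0$ and $\int f\,d\mu>0$, then $u(t,f)$ has positive variance and $\mathbb E\,e^{c\,u(t,f)^4}<\infty$ for some $c>0$. In particular $u(t,f)$ is not Gaussian.*
3. *If $\mathbb X$ is compact or $m\ge m_0$, there is $\gamma>0$ such that the correlation between any square integrable functions of $u(0)$ and of $u(t)$ is at most $e^{-\gamma|t|}$.*

**Remark 1.3.** The counterterm is chosen so that $\int\langle\phi_x\phi_y\rangle\,d\mu(y)=1/m_0$ for all $x$ when $m=m_0$. In general it depends on the position, as is usual without translation invariance. On vertex-transitive graphs it can be taken constant.

### 1.1 Related Literature

On $\mathbb R^2$ and $\mathbb R^3$ the $\Phi^4$ measure has many constructions; see [GH21] and the references there. The one closest to ours is that of Brydges, Fröhlich and Sokal [BFS83], who control the two-point function at weak coupling by second order skeleton inequalities. Bovier and Felder [BF84] extended those inequalities to all orders. Hairer and Steele [HS22] proved quartic tail bounds for $\Phi^4_3$, and we follow them in deducing non-Gaussianity from such bounds.

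On Euclidean space the full subcritical regime has been reached by modifying the equation. Chandra, Moinat and Weber [CMW23] colour the noise. Duch, Gubinelli and Rinaldi [DGR23] use a fractional Laplacian on $\mathbb R^3$ and obtain the measure, as we do, as a subsequential limit of lattice models.

Outside Euclidean space, regularity structures exist on homogeneous Lie groups [MS23] and on Riemannian manifolds [HS23], and $\Phi^4_3$ has been constructed on compact Riemannian manifolds [BDFT23]. For the linear Anderson model, [FMM26] treats some operators without translation invariance in the full subcritical regime, and [Tin26] surveys results on fractals and Heisenberg groups.

Fractals have long been proposed as models of field theory in non-integer dimension [Eyi89]. On metric measure spaces, Chen and Yang [CY26] treat the range in which Wick ordering suffices. We know of no earlier construction on such spaces beyond that range.

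### 1.2 A Motivating Class of Examples

The operators
$$\partial_x^2+|\sin x|^{2\sigma}\partial_y^2,\qquad \sigma\ge0, \tag{1.3}$$
on the two-dimensional torus have $w=2$ and $Q=2+\sigma$. For $\sigma=1$ this is a Hörmander operator whose homogeneous dimension jumps across $\{\sin x=0\}$, so that no single group models it. Our results cover all $\sigma<2$.

The product of two Sierpiński gaskets built on the $N$-simplex has spectral dimension
$$4\log(N+1)/\log(N+3),$$
which increases to four as $N\to\infty$. On these spaces we obtain $\Phi^4$ models in dimensions arbitrarily close to four, with a local operator and true white noise.

### 1.3 Structure and Contributions of the Paper

As the dimension approaches four, the number of divergent diagrams is unbounded. We never list them. Instead we estimate the exact self-energy, that is, the correction to the inverse of the two-point function.

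Section 2 shows that the Green's function is stable under a class of signed non-local perturbations of the Dirichlet form. Here the Poincaré inequality replaces the second order Taylor expansion.

Section 3 bounds the self-energy by the cube of a majorant of the two-point function. This is a one-step version of the continuous-time lace expansion of Brydges, Helmuth and Holmes [BHH21]; see also [Sak15]. Those works concern large distances above dimension four. We use the fact that the small parameter of the expansion, the bubble diagram, is finite at short distances exactly below dimension four.

Section 4 finds $\mathfrak c$ by a topological fixed point argument, combined with a bootstrap in position space in the spirit of [BHK18]. It then treats arbitrary masses by bounding the response to an external field.

Section 5 proves the two theorems. It also adapts the argument of Aizenman [Aiz82] and Fröhlich [Frö82] to show that the threshold four cannot be raised.

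### 1.4 Open Problems and Wider Context

| Spectral dimension | Examples | Continuum limits of (1.2) |
|---|---|---|
| in $[2,4)$ | (1.3) with $\sigma<2$; products of two gaskets | Non-Gaussian (Theorem 1.2) |
| $4$ | first Heisenberg group | Open; Gaussian on $\mathbb Z^4$ [ADC21] |
| above $4$ | all other non-abelian Carnot groups | Gaussian if the susceptibility is bounded (Proposition 5.1) |

Our limits are subsequential. We do not prove that they are unique, and we do not give a pathwise formulation of the limiting equation. The method also depends on the ferromagnetic structure of (1.2), so it is not a solution theory for general nonlinearities.

**Notation.** On a graph, $\int f=\int f(x)\,dx=\sum_xf(x)\mu(x)$ and $(f,g)=\int fg$. Operators are identified with their kernels with respect to $\mu$, so the identity has kernel $I(x,y)=\mathbf 1_{x=y}/\mu(x)$. Covariances are written $\langle F;F'\rangle$. A constant is *structural* if it depends only on $w,Q,C_0$ in Assumption 2.1, and $\lesssim$ hides structural constants.

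## 2 Analysis on Weighted Graphs

A *weighted graph of mesh* $\varepsilon\in(0,1]$ is a finite metric space $(X,d)$ whose distinct points are at distance at least $\varepsilon$, together with weights $\mu(x)>0$ and conductances $c_{xy}=c_{yx}\ge0$. Set
$$\mathcal Lf(x)=\frac1{\mu(x)}\sum_yc_{xy}\big(f(y)-f(x)\big),\qquad \mathcal E_B(f)=\frac12\sum_{x,y\in B}c_{xy}\big(f(x)-f(y)\big)^2 .$$
We write $\mathcal E=\mathcal E_X$ and $\mathcal E_1(f)=\mathcal E(f)+\|f\|_2^2$. Further, $B(x,r)=\{y:d(x,y)<r\}$, $V(x,r)=\mu(B(x,r))$ and $\rho(x,y)=d(x,y)\vee\varepsilon$.

**Assumption 2.1.** There are $0<w\le Q$ and $C_0\ge1$ such that $c_{xy}=0$ when $d(x,y)>C_0\varepsilon$, and the following hold for all $x,y\in X$.

- **(V)** $V(x,1)\ge C_0^{-1}$, and $V(x,R)\le C_0(R/r)^QV(x,r)$ for $\varepsilon\le r\le R$. If also $R\le1$, then $V(x,R)\ge C_0^{-1}(R/r)^wV(x,r)$.
- **(P)** For $\varepsilon\le r\le1$ and all $f$, $\ \inf_{a\in\mathbb R}\int_{B(x,r)}|f-a|^2\le C_0r^w\mathcal E_{B(x,C_0r)}(f)$.
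- **(C)** For $\varepsilon\le r\le1$ there is $\zeta:X\to[0,1]$, equal to $1$ on $B(x,r)$ and to $0$ off $B(x,2r)$, with $\mathcal E(\zeta)\le C_0r^{-w}V(x,r)$.
- **(G)** For $\varepsilon\le R\le1$ and $\rho=\rho(x,y)$,
$$(R^{-w}-\mathcal L)^{-1}(x,y)\le C_0\frac{\rho^w}{V(x,\rho)}\log(2+R/\rho)\,e^{-\rho/(C_0R)} .$$

Given (V), the last three conditions are the usual consequences of two-sided sub-Gaussian heat kernel bounds with walk dimension $w$. See [BB04] for (P) and (C); (G) follows by integrating the upper bound in time. The condition $w\le Q$ leaves out dimensions below two, where the free field is a function and no renormalisation is needed.

Until Section 5.2 we impose Assumption 2.1 with $Q<2w$, and we put $\delta=(2w-Q)/4$. Note that $V(x,r)\gtrsim r^Q$ for $\varepsilon\le r\le1$.

### 2.1 A Majorant for the Green's Function

For $r\ge\varepsilon$ define
$$\mathsf g(x,r)=\frac{\min(r^{w-\delta},r^{-1})}{V(x,r)},\qquad \mathsf G(x,y)=\max\big\{\mathsf g(x,\rho(x,y)),\ \mathsf g(y,\rho(x,y))\big\}.$$
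By (G), the Green's function $G=(1-\mathcal L)^{-1}$ satisfies $G\le C_1\mathsf G$ for a structural $C_1$.

**Lemma 2.2.** *One has $\mathsf G(z,y)\lesssim\mathsf G(x,y)$ whenever $\rho(z,y)\ge\rho(x,y)/4$. Moreover,*
$$\mathsf G(x,y)\lesssim(\rho(x,y)\wedge1)^{w-\delta-Q},\qquad \int_{B(x,r)}\mathsf G(x,y)\,dy\lesssim(r\wedge1)^{w-\delta}\quad(r\ge\varepsilon), \tag{2.1}$$
$$\int_{B(x,r)}\mathsf G(x,y)^2dy\lesssim V(x,r)\,\mathsf g(x,r)^2\lesssim r^{2\delta}\quad(\varepsilon\le r\le3),\qquad\int\mathsf G(x,y)^2dy\lesssim1, \tag{2.2}$$
$$\int\mathsf G(x,v)\mathsf G(v,y)\,dv\lesssim\mathsf G(x,y),\qquad\int\mathsf G(x,v)\mathsf G(z,v)\mathsf G(v,y)^2dv\lesssim\mathsf G(x,y)\mathsf G(z,y). \tag{2.3}$$

*Proof.* By (V), the two entries of the maximum defining $\mathsf G$ are comparable, $\mathsf g(x,2r)\asymp\mathsf g(x,r)$, and $\mathsf g(x,R)\lesssim\mathsf g(x,r)$ for $R\ge r$. This gives the first claim.

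The pointwise bound in (2.1) follows from $V(x,r)\gtrsim (r\wedge 1)^Q$. The integrals in (2.1) and (2.2) are estimated on dyadic shells. For (2.2), the shell of radius $s\le r\le3$ contributes at most a constant times $s^{2w-2\delta}(r/s)^Q/V(x,r)$, and $2w-2\delta-Q=2\delta>0$.

One of $\rho(x,v)$ and $\rho(v,y)$ is at least $\rho(x,y)/2$. Hence
$$\mathsf G(x,v)\mathsf G(v,y)\lesssim\mathsf G(x,y)\big(\mathsf G(x,v)+\mathsf G(v,y)\big).$$
Applying this once gives the first bound in (2.3). Applying it twice, followed by Cauchy–Schwarz and (2.2), gives the second. ∎

### 2.2 Signed Non-Local Perturbations

For a symmetric kernel $J$ let
$$\mathcal J(f,g)=\frac12\iint J(a,b)\big(f(a)-f(b)\big)\big(g(a)-g(b)\big)\,da\,db .$$

**Proposition 2.3.** *There are structural constants $\theta\in(0,1]$ and $K\ge C_1$ with the following property. If $|J(a,b)|\le\theta\,\mathsf G(a,b)^3$ for $a\ne b$, then $|\mathcal J(f,f)|\le\frac12\mathcal E_1(f)$ for all $f$, and the Green's function $G_J$ of the form $\mathcal E_1+\mathcal J$ satisfies $|G_J|\le K\mathsf G$.*

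**Remark 2.4.** The kernel $J$ has no sign, so there is no maximum principle. Also, $\int|J(a,b)|\,db$ may diverge as $\varepsilon\to0$.

*Proof.* **Step 1: the form bound.** Let $\nu$ range over the powers of two in $(\varepsilon,\frac12]$, and put
$$D_\nu f(a)^2=\frac{\nu^{-w}}{V(a,\nu)}\int_{B(a,\nu)}|f(a)-f(b)|^2db .$$
By doubling and (P), $\int_{B(z,\nu)}(D_\nu f)^2\lesssim\mathcal E_{B(z,2C_0\nu)}(f)$. Summing over a maximal $\nu$-separated set gives
$$\int_{B(z,r)}(D_\nu f)^2\lesssim\mathcal E_{B(z,r+2C_0\nu)}(f)\qquad\text{for all }r>0. \tag{2.4}$$

If $\nu/2\le d(a,b)<\nu$, then $\mathsf G(a,b)^3\lesssim\nu^{5\delta-w}/V(a,\nu)$, because $3w-3\delta-2Q=5\delta-w$. If $d(a,b)\ge\frac12$, then $\mathsf G(a,b)^3\lesssim\mathsf G(a,b)$. Therefore
$$\mathcal B(f,g):=\iint\mathsf G(a,b)^3\,|f(a)-f(b)|\,|g(a)-g(b)|\,da\,db$$
satisfies
$$\mathcal B(f,g)\lesssim\iint\mathsf G(a,b)\big(|f(a)|+|f(b)|\big)\big(|g(a)|+|g(b)|\big)\,da\,db+\sum_\nu\nu^{5\delta}\int D_\nu f\,D_\nu g . \tag{2.5}$$
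By (2.1) and (2.4), $\mathcal B(f,f)\lesssim\mathcal E_1(f)$. Since $|\mathcal J|\le\theta\mathcal B$, the form bound holds for small $\theta$.

**Step 2: a Caccioppoli inequality.** Fix $y$. Let $F=G_J(\cdot,y)$ and $A=\max_z|F(z)|/\mathsf G(z,y)$. With $c_1=1/(4+2C_0)$, we claim that
$$\mathcal E_{B(z,r)}(F)\lesssim A^2\,\mathsf G(z,y)^2\,r^{-w}V(z,r)\qquad\text{if }\varepsilon\le r\le c_1(\rho(z,y)\wedge1). \tag{2.6}$$
Write $\rho=\rho(z,y)$, and let $\zeta$ be the cutoff from (C) for $B(z,r)$. Then $\zeta(y)=0$. Testing the equation for $F$ against $\zeta^2F$ gives
$$\mathcal E_1(\zeta F)+\mathcal J(\zeta F,\zeta F)=\frac12\sum_{a,b}\big(c_{ab}+J(a,b)\mu(a)\mu(b)\big)F(a)F(b)\big(\zeta(a)-\zeta(b)\big)^2 .$$
By Step 1 the left side is at least $\frac12\mathcal E_{B(z,r)}(F)$. On the right side we may assume by symmetry that $a\in B(z,2r)$, so that $|F(a)|\lesssim A\,\mathsf G(z,y)$.

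If $d(b,y)\ge\rho/4$, the same bound holds for $F(b)$. These terms sum to at most a constant times
$$A^2\mathsf G(z,y)^2\big(\mathcal E(\zeta)+\mathcal B(\zeta,\zeta)\big)\lesssim A^2\mathsf G(z,y)^2r^{-w}V(z,r).$$
If $d(b,y)<\rho/4$, then $c_{ab}=0$ and $\mathsf G(a,b)\lesssim\mathsf G(z,y)$. By (2.1) these terms sum to at most a constant times $A^2V(z,r)\mathsf G(z,y)^4(\rho\wedge1)^{w-\delta}$. Finally,
$$\mathsf G(z,y)^2(\rho\wedge1)^{w-\delta}\lesssim(\rho\wedge1)^{5\delta-w}\le r^{-w}.$$
This proves (2.6).

**Step 3: the pointwise bound.** Fix also $x$, and let $H=G(\cdot,x)$. Step 2 with $J=0$ applies to $H$, with $x$ and $C_1$ in place of $y$ and $A$. For a given $\nu$ define
$$r(z)=\nu\vee c_2\min\{\rho(z,x),\rho(z,y),1\},\qquad c_2=c_1/(1+2C_0).$$
We claim that
$$\frac1{V(z,r(z))}\int_{B(z,r(z))}(D_\nu F)^2\lesssim A^2\,r(z)^{-w}\,\mathsf g\big(y,\rho(z,y)\vee\nu\big)^2 . \tag{2.7}$$
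If $r(z)>\nu$, this follows from (2.4) and (2.6). If $r(z)=\nu$, the left side is at most a constant times $\nu^{-w}$ times the average of $F^2$ over $B(z,2\nu)$. That average is bounded by the first claim of Lemma 2.2 when $\rho(z,y)\ge4\nu$, and by (2.2) on $B(y,6\nu)$ otherwise. The analogue of (2.7) holds for $H$.

The function $r(\cdot)$ is $\frac12$-Lipschitz. By Fubini and doubling, the integral of a non-negative function is therefore at most a constant times the integral over $z$ of its averages on $B(z,r(z))$. With Cauchy–Schwarz and (2.7), this gives
$$\int D_\nu F\,D_\nu H\lesssim A\int r(z)^{-w}\,\mathsf g\big(x,\rho(z,x)\vee\nu\big)\,\mathsf g\big(y,\rho(z,y)\vee\nu\big)\,dz .$$
Where $\rho(z,x)\le\rho(z,y)$, the last factor is $\lesssim\mathsf G(x,y)$, and $r(z)\asymp(\rho(z,x)\vee\nu)\wedge1$. On dyadic shells around $x$, the remaining integral is at most a constant times
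$$\sum_{s\ge\nu\text{ dyadic}}(s\wedge1)^{-w}\min(s^{w-\delta},s^{-1})\lesssim\nu^{-\delta}.$$
The other region is symmetric. Thus $\int D_\nu F\,D_\nu H\lesssim A\nu^{-\delta}\mathsf G(x,y)$.

Insert this in (2.5), and bound the first term there by (2.1) and (2.3). We obtain $\mathcal B(F,H)\lesssim A\,\mathsf G(x,y)$. Now
$$F(x)=\mathcal E_1(F,H)=G(x,y)-\mathcal J(F,H).$$
Hence $A\le C_1+C\theta A$ with $C$ structural. For small $\theta$ this gives $A\le2C_1=:K$. ∎

### 2.3 Concrete Examples

**Hörmander and Grushin operators.** Consider Hörmander vector fields on a compact connected manifold of dimension at least two, with a smooth measure and the Carnot–Carathéodory distance. The volume bounds in (V) hold with $w=2$ and with $Q$ the largest pointwise homogeneous dimension [NSW85]. The Poincaré inequality holds by [Jer86]. For (1.3) one has $V((x,y),r)\asymp r^2(|\sin x|+r)^\sigma$ for $r\le1$, and the Poincaré inequality is in [FGW94].

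Let $X$ be a maximal $\varepsilon$-separated set, let $\mu(x)$ be the measure of the Voronoi cell of $x$, and take any symmetric conductances $c_{xy}\asymp\varepsilon^{-2}\mu(x)\mathbf 1_{d(x,y)\le3\varepsilon}$. Then (V) and (P) pass to $X$ [CSC95], truncated distance functions give (C), and the Gaussian bounds of [Del99] give (G). Our theorems apply when $Q<4$.

**Products of gaskets.** Equip the level $n$ graph of the gasket on the $N$-simplex with normalised counting measure and jump rate $(N+3)^n$ along each edge. It satisfies sub-Gaussian estimates with $w=\log_2(N+3)$, uniformly in $n$; see [HK04]. On the product of two copies, (P) and (C) tensorise, and (G) follows by integrating the product of the heat kernels. Here $Q=2\log_2(N+1)<2w$. Dilating these graphs gives the unbounded spaces as well.

## 3 Random Walks and the Self-Energy

In this section $\lambda>0$ and the function $\mathfrak m=m-\mathfrak c$ are arbitrary. An *environment* is a pair $\mathsf e=(\tau,h)$, where $\tau:X\to[0,\infty)$ and $h\ge0$ is a constant. We write $\mathsf e+\ell=(\tau+\ell,h)$, and abbreviate $(\tau,0)$ to $\tau$. Let
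$$Z(\mathsf e)=\int_{\mathbb R^X}\exp\Big(-\tfrac12\mathcal E(\phi)-\int\Big[\tfrac\lambda4(\phi^2+2\tau)^2+\tfrac{\mathfrak m}2(\phi^2+2\tau)-h\phi\Big]\Big)d\phi ,$$
and let $\langle\cdot\rangle_{\mathsf e}$ be the corresponding expectation. This is the measure (1.2) with mass $\mathfrak m+2\lambda\tau$ and external field $h$.

Put $S_\tau(x,y)=\langle\phi_x\phi_y\rangle_\tau$, $S=S_0$, and
$$k_{\mathsf e}(z):=-\frac1{\mu(z)}\frac{\partial\log Z(\mathsf e)}{\partial\tau(z)}=\mathfrak m(z)+2\lambda\tau(z)+\lambda\langle\phi_z^2\rangle_{\mathsf e}. \tag{3.1}$$

### 3.1 Correlation Inequalities

The following inequalities hold for every finite ferromagnet with quartic single-site potentials, which may vary from site to site [SG73].

- **Griffiths.** In a non-negative external field, monomials in $\phi$ have non-negative expectations and covariances.
- **GHS.** In a non-negative external field, the third cumulants of $\phi$ are non-positive.
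- **Lebowitz.** In zero field, $\langle\phi_v^2;\phi_x\phi_y\rangle\le2\langle\phi_v\phi_x\rangle\langle\phi_v\phi_y\rangle$.

Differentiating in $\tau$ and using Griffiths and Lebowitz, we get for $\ell\ge0$
$$0\le S_\tau(x,y)-S_{\tau+\ell}(x,y)\le2\lambda\int S_\tau(x,v)\,\ell(v)\,S_\tau(v,y)\,dv . \tag{3.2}$$
Griffiths and GHS give, for $\mathsf e=(\tau,h)$,
$$0\le\langle\phi_x;\phi_v\rangle_{\mathsf e}\le S_\tau(x,v),\qquad0\le\langle\phi_x;\phi_v^2\rangle_{\mathsf e}\le2\langle\phi_v\rangle_{\mathsf e}\langle\phi_x;\phi_v\rangle_{\mathsf e}. \tag{3.3}$$

### 3.2 The Random Walk Representation

Let $Y$ be the Markov chain with generator $\mathcal L$, and let $\ell_t(v)=\int_0^tI(Y_{t'},v)\,dt'$ be its local time. Define measures on local times by
$$W^{\mathsf e}_{x,z}(d\ell)=\int_0^\infty\mathbf E_x\Big[I(Y_t,z)\,\frac{Z(\mathsf e+\ell_t)}{Z(\mathsf e)}\,\mathbf 1_{\ell_t\in d\ell}\Big]dt .$$
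They are finite, since $Z$ has Gaussian decay in $\tau$ and $\int\ell_t=t$. We denote the total mass of $W^{\mathsf e}_{x,z}$ by $T_{\mathsf e}(x,z)$.

**Lemma 3.1.** *Let $\mathsf e=(\tau,h)$ and $\mathsf e'$ be environments, let $F$ be a polynomial in $\phi$, and let $\nabla_z=\mu(z)^{-1}\partial/\partial\phi_z$. Then*
$$\langle\phi_xF\rangle_{\mathsf e}=\int dz\int W^{\mathsf e}_{x,z}(d\ell)\,\langle\nabla_zF+hF\rangle_{\mathsf e+\ell}, \tag{3.4}$$
$$T_{\mathsf e}(x,y)=T_{\mathsf e'}(x,y)-\int dz\int W^{\mathsf e}_{x,z}(d\ell)\,\big(k_{\mathsf e+\ell}-k_{\mathsf e'+\ell}\big)(z)\,T_{\mathsf e'+\ell}(z,y). \tag{3.5}$$
*Moreover $T_\tau=S_\tau$, $T_{\mathsf e}\le S_\tau$, and*
$$\int W^{\mathsf e}_{x,z}(d\ell)\,\ell(v)\le S_\tau(x,v)\,S_\tau(v,z). \tag{3.6}$$

*Proof.* Formula (3.4) is the representation of [BFS82], and we recall its proof. Put $\Psi(x,\tau)=Z(\mathsf e)\langle\phi_xF\rangle_{\mathsf e}$. Integration by parts in $\phi_x$ gives
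$$\Big(\mathcal L_x+\frac1{\mu(x)}\frac\partial{\partial\tau(x)}\Big)\Psi=-Z(\mathsf e)\langle\nabla_xF+hF\rangle_{\mathsf e}.$$
The operator on the left generates $(Y_t,\tau+\ell_t)$, and $\Psi$ decays rapidly in $\tau$. So (3.4) is Dynkin's formula. Taking $F=\phi_y$ and $h=0$ gives $T_\tau=S_\tau$.

For (3.5), fix a path on $[0,t]$ and let
$$\Phi(t')=\frac{Z(\mathsf e+\ell_{t'})}{Z(\mathsf e)}\cdot\frac{Z(\mathsf e'+\ell_t)}{Z(\mathsf e'+\ell_{t'})},\qquad0\le t'\le t .$$
Then $\Phi(0)$ and $\Phi(t)$ are the weights of the path in $\mathsf e'$ and in $\mathsf e$. By (3.1),
$$\Phi'(t')=-\Phi(t')\,\big(k_{\mathsf e+\ell_{t'}}-k_{\mathsf e'+\ell_{t'}}\big)(Y_{t'}).$$
Multiply by $I(Y_t,y)$, integrate over $0<t'<t$, and take expectations. By the Markov property, the part of the path after time $t'$ contributes $T_{\mathsf e'+\ell_{t'}}(Y_{t'},y)$. This is (3.5).

By Griffiths, $k_{\mathsf e+\ell}\ge k_{\tau+\ell}$, so (3.5) gives $T_{\mathsf e}\le S_\tau$. By the Markov property again, the left side of (3.6) equals $\int W^{\mathsf e}_{x,v}(d\ell)\,T_{\mathsf e+\ell}(v,z)$. Since $T_{\mathsf e+\ell}\le S_{\tau+\ell}\le S_\tau$, (3.6) follows. ∎

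### 3.3 Bounds on the Self-Energy

The *self-energy* is the symmetric kernel $\Pi$ defined by $S^{-1}=-\mathcal L+\mathfrak m+\Pi$. Integration by parts shows that
$$(\Pi S)(x,y)=\lambda\langle\phi_x^3\phi_y\rangle . \tag{3.7}$$

**Proposition 3.2.** *Let $\mathsf S\ge S$ be a symmetric, strictly positive kernel such that, for all $x,y,z$,*
$$\int\mathsf S(x,v)\mathsf S(z,v)\mathsf S(v,y)^2dv\le\mathsf B\,\mathsf S(x,y)\mathsf S(z,y). \tag{3.8}$$
*If $\lambda\mathsf B\le\frac1{10}$, then*
$$|\Pi(x,y)|\le3\lambda\,\mathsf S(x,x)I(x,y)+9\lambda^2\,\mathsf S(x,y)^3 .$$

*Proof.* Define the kernel $N_\tau$ by $S_\tau=(I+N_\tau)S$. Let $\beta\ge0$ be the least constant such that, for all $\tau\ge0$ and all $x,y$,
$$|N_\tau(x,y)|\le\mathsf S(x,y)\Big(2\lambda\tau(y)+\beta\lambda^2\int\mathsf S(y,v)^2\tau(v)\,dv\Big). \tag{3.9}$$
It is finite by (3.2), because $X$ is finite and $\mathsf S>0$.

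Apply (3.5) with $\mathsf e=\tau$ and $\mathsf e'=0$, and multiply by $S^{-1}$ on the right:
$$N_\tau(x,y)=-\int dz\int W^\tau_{x,z}(d\ell)\,(k_{\tau+\ell}-k_\ell)(z)\,\big(I(z,y)+N_\ell(z,y)\big).$$
We use three estimates. By (3.1) and (3.2),
$$|k_{\tau+\ell}-k_\ell|(z)\le2\lambda\tilde\tau(z),\qquad\tilde\tau(z):=\tau(z)+\lambda\int\mathsf S(z,v)^2\tau(v)\,dv .$$
By (3.9), (3.6) and (3.8),
$$\int W^\tau_{x,z}(d\ell)\,|N_\ell(z,y)|\le\lambda(2+\beta\lambda\mathsf B)\,\mathsf S(x,y)\,\mathsf S(z,y)^2 .$$
By (3.8) with two points equal,
$$\int\tilde\tau(z)\,\mathsf S(z,y)^2dz\le(1+\lambda\mathsf B)\int\mathsf S(y,v)^2\tau(v)\,dv .$$
Together they reproduce (3.9) with $2+2(2+\beta\lambda\mathsf B)(1+\lambda\mathsf B)$ in place of $\beta$. By minimality $\beta\le6.4+0.22\beta$, so $\beta\le9$.

Now take $\tau=tI(x,\cdot)$. At $t=0$ one has $\partial_tS_\tau(x,y)=-\lambda\langle\phi_x^2;\phi_x\phi_y\rangle$. So (3.7) gives
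$$\Pi(x,y)=\lambda S(x,x)I(x,y)-\partial_tN_\tau(x,y)\big|_{t=0},$$
and the claim follows from (3.9). ∎

## 4 Renormalisation and A Priori Bounds

Let $\mathsf S=2K\mathsf G$. By Lemma 2.2 there is a structural $\mathsf B$ such that (3.8) holds and $\int\mathsf S(x,y)^2dy\le\mathsf B$. Fix a structural $\lambda_0>0$ with
$$\lambda_0\mathsf B\le\tfrac1{10},\qquad 9\lambda_0^2(2K)^3\le\theta .$$
Throughout this section $0<\lambda\le\lambda_0$. Section 5 removes this restriction by scaling.

### 4.1 The Counterterm

**Proposition 4.1.** *There is $\mathfrak c:X\to\mathbb R$ such that the two-point function $S$ of (1.2) at $m=1$ satisfies*
$$S\le K\mathsf G,\qquad S1=1,\qquad(f,Sf)\ge\tfrac23(f,Gf)\quad\text{for all }f .$$

*Proof.* Let $\mathcal K=\{\mathfrak b\in\mathbb R^X:\|\mathfrak b\|_\infty\le4\max\mathsf S\}$. For $(\lambda',\mathfrak b)\in[0,\lambda]\times\mathcal K$, consider (1.2) with coupling $\lambda'$, with $m=1$ and with $\mathfrak c=\lambda'\mathfrak b$. By dominated convergence, its moments are continuous in $(\lambda',\mathfrak b)$, including at $\lambda'=0$. Hence so is
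$$\Theta(\lambda',\mathfrak b)(x)=\big\langle\phi_x^3\,\phi(S^{-1}1)\big\rangle .$$
By (3.7), $\lambda'\Theta=\Pi1$.

Let $P$ be the nearest point projection onto $\mathcal K$. Browder's theorem [Bro60] states that a continuous one-parameter family of self-maps of a compact convex subset of $\mathbb R^n$ has a connected set of fixed points that projects onto the whole parameter interval. Let $\mathcal C\subset[0,\lambda]\times\mathcal K$ be such a set for $P\Theta$.

Take a point of $\mathcal C$ at which $\lambda'>0$ and $S\le2K\mathsf G$. Proposition 3.2 gives $|\Theta|\le(3+9\lambda'\mathsf B)\max\mathsf S$, so $\Theta\in\mathcal K$. Therefore $\mathfrak b=\Theta$, that is, $\mathfrak c=\Pi1$. Consequently
$$S^{-1}=1-\mathcal L+\Pi-\mathfrak c$$
is the operator of the form $\mathcal E_1+\mathcal J$ with $J=-\Pi$. By Proposition 3.2 and the choice of $\lambda_0$, Proposition 2.3 applies. It yields $S\le K\mathsf G$ and the lower bound on $(f,Sf)$. Also $S^{-1}1=1$.

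Thus the continuous function $\max_{x,y}S(x,y)/\mathsf G(x,y)$ on $\mathcal C$ takes no value in $(K,2K]$ where $\lambda'>0$. Where $\lambda'=0$ it is at most $K$, since $S=G$. By connectedness it is at most $K$ on all of $\mathcal C$. Any point of $\mathcal C$ with $\lambda'=\lambda$ now proves the proposition. ∎

The argument can be restricted to functions $\mathfrak b$ invariant under the automorphisms of the graph. This justifies the last sentence of Remark 1.3.

### 4.2 Large Masses

Fix this $\mathfrak c$, and use the notation of Section 3 with $\mathfrak m=1-\mathfrak c$. For $s\ge0$, the model with $m=1+s$ corresponds to the constant function $\tau_s=s/(2\lambda)$. Write
$$S^s=S_{\tau_s},\qquad\chi_s=S^s1,\qquad\bar\chi_s=\max_x\chi_s(x),\qquad\mathsf b(s)=\max_x\int S^s(x,y)S(x,y)\,dy .$$
Then $S^s\le S$, $\chi_s\le1$ and $\mathsf b(s)\le\mathsf B$. Let $\kappa=2\delta/(2\delta+Q)\in(0,1)$.

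**Lemma 4.2.** *For $s\ge0$ one has $S\le S^s+sS^sS$ pointwise, and hence $\chi_s\ge1/(1+s)$. For $s\ge1$ and a structural $C$,*
$$\mathsf b(s)\le Cs^{-\kappa},\qquad\bar\chi_s\le s^{-1}(1+Cs^{-\kappa}).$$

*Proof.* By (3.5),
$$S(x,y)-S^s(x,y)=\int dz\int W^{\tau_s}_{x,z}(d\ell)\,(k_{\tau_s+\ell}-k_\ell)(z)\,S_\ell(z,y). \tag{4.1}$$
By (3.1) and the infinitesimal form of (3.2),
$$0\le s-\lambda\int_0^s\mathsf b\ \le\ k_{\tau_s+\ell}-k_\ell\ \le\ s .$$
The upper bound gives the first assertion.

By (3.2) and $S1=1$, we have $S_\ell1(z)\ge1-2\lambda\int S(z,v)\ell(v)\,dv$. By (3.6),
$$\int dz\int W^{\tau_s}_{x,z}(d\ell)\int S(z,v)\ell(v)\,dv\le\mathsf b(s)\chi_s(x). \tag{4.2}$$
Integrating (4.1) over $y$ therefore gives
$$1\ge\Big(s-\lambda\int_0^s\mathsf b\Big)\big(1-2\lambda\mathsf b(s)\big)\chi_s(x). \tag{4.3}$$
In particular $\bar\chi_s\le2/s$.

Split the integral defining $\mathsf b(s)$ at distance $r\le1$. By (2.1) and (2.2), $\mathsf b(s)\lesssim r^{2\delta}+r^{-Q}\bar\chi_s$. This also holds for $r<\varepsilon$, because $S\lesssim\varepsilon^{-Q}$. The choice $r=s^{-1/(2\delta+Q)}$ gives the bound on $\mathsf b$. Inserting it in (4.3) gives the bound on $\bar\chi_s$. ∎

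Let $\bar M(m,h)$ be the maximum over $x$ of $\langle\phi_x\rangle$ in the model (1.2) with mass $m$ and constant external field $h$. By Lemma 4.2, the linear response at $m=1+s$ is close to $h/s$. We next show that the quartic term reduces it by a fixed fraction when $h$ is large.

**Lemma 4.3.** *There is a structural $s_0\ge1$ such that, for $s\ge s_0$ and $h\ge(s^3/\lambda)^{1/2}$,*
$$\bar M(1+s,h)\le\frac{14}{15}\,\frac hs .$$

*Proof.* First let $h>0$ be arbitrary. Put $\alpha=h\bar\chi_s$ and $\mathsf b=\mathsf b(s)$. For $\tau\ge\tau_s$ let
$$M_\tau(z)=\langle\phi_z\rangle_{(\tau,h)},\qquad\Delta_\tau(z)=\langle\phi_z^2\rangle_{(\tau,h)}-\langle\phi_z^2\rangle_\tau .$$
By (3.4), $M_\tau=hT_{(\tau,h)}1\le\alpha$. By Griffiths and (3.3),
$$0\le\Delta_\tau\le\alpha^2,\qquad0\le M_\tau(z)-M_{\tau+\ell}(z)\le2\lambda\alpha\int S^s(z,v)\ell(v)\,dv . \tag{4.4}$$
Identity (3.5) with $\mathsf e=\tau$ and $\mathsf e'=(\tau,h)$ reads
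$$T_{(\tau,h)}(x,y)=S_\tau(x,y)-\lambda\int dz\int W^\tau_{x,z}(d\ell)\,\Delta_{\tau+\ell}(z)\,T_{(\tau+\ell,h)}(z,y). \tag{4.5}$$

We begin with a lower bound on $\Delta_\tau$. By (3.4),
$$\langle\phi_z^2\rangle_{(\tau,h)}=T_{(\tau,h)}(z,z)+h\int dy\int W^{(\tau,h)}_{z,y}(d\ell)\,M_{\tau+\ell}(z).$$
By (4.4) and (4.5), the first term is at least $S_\tau(z,z)-\lambda\mathsf b\alpha^2$. By (4.4) and (3.6), the second is at least $M_\tau(z)^2-2\lambda\mathsf b\alpha^2$. Hence
$$\Delta_\tau\ge M_\tau^2-3\lambda\mathsf b\alpha^2 . \tag{4.6}$$

Write $M=M_{\tau_s}$. Multiplying (4.5) by $h$ and integrating over $y$ gives
$$M(x)=h\chi_s(x)-\lambda\int dz\int W^{\tau_s}_{x,z}(d\ell)\,\Delta_{\tau_s+\ell}(z)\,M_{\tau_s+\ell}(z).$$
The integrand is at most $\alpha^3$. By (4.4) and (4.6) it is at least
$$M(z)^3-6\lambda\alpha^3\int S^s(z,v)\ell(v)\,dv-3\lambda\mathsf b\alpha^3 .$$
Using (4.2), we obtain
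$$h\chi_s-\lambda\alpha^3\bar\chi_s\ \le\ M\ \le\ \alpha-\lambda S^s(M^3)+9\lambda^2\mathsf b\,\alpha^3\bar\chi_s . \tag{4.7}$$

Now choose $h=h_s:=(4\lambda\bar\chi_s^3)^{-1/2}$, so that $\lambda\alpha^2\bar\chi_s=\frac14$. By Lemma 4.2, as $s\to\infty$ we have $\mathsf b\to0$ and $s\chi_s(x)\to1$, uniformly in $x$ and at a structural rate. For large $s$, the lower bound in (4.7) gives $M\ge\frac23\alpha$. The upper bound then gives
$$M\le\big(1-\tfrac2{27}+o(1)\big)\frac{h_s}s\le\frac{14}{15}\,\frac{h_s}s .$$
Also $h_s\le(s^3/\lambda)^{1/2}$ for large $s$. By GHS, $\langle\phi_x\rangle$ is concave in $h\ge0$, and it vanishes at $h=0$. So $\langle\phi_x\rangle/h$ is non-increasing, and the bound extends to all $h\ge h_s$. ∎

### 4.3 Arbitrary Masses

By the GHS inequality, an increase of the mass can be compensated by an increase of the field. The same use of GHS underlies a well-known differential inequality for the Ising magnetisation [ABF87].

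**Proposition 4.4.** *For all $m\in\mathbb R$ and $h_0>0$,*
$$\bar M(m,h_0)\lesssim\Big(\frac{1+|m|}\lambda\Big)^{1/2}+\Big(\frac{h_0}\lambda\Big)^{1/3}.$$

*Proof.* Solve $h'(t)=\bar M(m+t,h(t))$ with $h(0)=h_0$. The right side is non-negative and locally Lipschitz. By GHS it grows at most linearly in $h$, so the solution is global. In the model with mass $m+t$ and field $h(t)$, (3.3) gives
$$\frac d{dt}\langle\phi_x\rangle=\int\Big(h'\langle\phi_x;\phi_z\rangle-\tfrac12\langle\phi_x;\phi_z^2\rangle\Big)dz\ge\int\big(h'-\langle\phi_z\rangle\big)\langle\phi_x;\phi_z\rangle\,dz\ge0 .$$
Thus $h'$ is non-decreasing, and $th'(0)\le h(t)\le h_0+th'(t)$.

Let $s\ge s_0+29|1-m|$ and $t=s+1-m$, so that $\frac{28}{29}s\le t\le\frac{30}{29}s$. If $h(t)<(s^3/\lambda)^{1/2}$, then $h'(0)\le2(s/\lambda)^{1/2}$. Otherwise Lemma 4.3 gives
$$h'(t)\le\frac{14}{15s}\big(h_0+th'(t)\big)\le\frac{h_0}s+\frac{28}{29}h'(t),$$
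so $h'(0)\le h'(t)\le29h_0/s$. In both cases
$$\bar M(m,h_0)=h'(0)\le2(s/\lambda)^{1/2}+29h_0/s .$$
Take $s=s_0+29|1-m|+(\lambda h_0^2)^{1/3}$. ∎

## 5 Applications to the Φ⁴ Equation

### 5.1 Below Dimension Four

For the spectral gap we use one more result, due to Ding, Song and Sun [DSS23]. In a finite ferromagnet with an arbitrary external field, of either sign and varying in space, the covariance $\langle\phi_x;\phi_y\rangle$ is at most its value in zero field. It is non-negative by the FKG inequality. The result passes from Ising spins to quartic potentials by [SG73]. Its use to turn susceptibility bounds into functional inequalities is due to Bauerschmidt and Dagallier [BD24]. We phrase that argument through stochastic localisation, as in [CE22].

*Proof of Theorem 1.1.* **Scaling.** For $\varepsilon\le R\le1$, replace $d$, $\mu$, $\mathcal L$ and $\phi$ by
$$R^{-1}d,\qquad R^{-Q}\mu,\qquad R^w\mathcal L,\qquad R^{(Q-w)/2}\phi .$$
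The new graph has mesh $\varepsilon/R$ and satisfies Assumption 2.1 with $C_0^2$ in place of $C_0$. The measure (1.2) keeps its form, with coupling $\lambda R^{2w-Q}$ and mass $R^w(m-\mathfrak c)$. Time is rescaled by a constant factor.

Since $Q<2w$, we can fix $R$ such that the new coupling is at most the $\lambda_0$ associated with $C_0^2$. Set $\varepsilon_0=R$ and $m_0=R^{-w}$. The three assertions change under this scaling only through constants depending on $R$. So we may assume that $\lambda\le\lambda_0$ and $m_0=1$, and we take $\mathfrak c$ from Proposition 4.1.

**Assertion 1.** By Griffiths, $\langle e^{\phi(f)}\rangle\le\langle e^{\phi(|f|)}\rangle$. The derivative of $t\mapsto\log\langle e^{t\phi(|f|)}\rangle$ is the mean of $\phi(|f|)$ in the external field $t|f|$. For $0\le t\le1$ this is at most $\|f\|_1\bar M(m,\|f\|_\infty)$, again by Griffiths. Now apply Proposition 4.4.

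**Assertion 2.** For $m\le1$ this follows from Proposition 4.1 and monotonicity in the mass. Let $m=1+s$ with $s>0$. The operators $S$ and $S^s$ are positive definite with norm at most one. By Cauchy–Schwarz,
$$(f,S^sSf)\le(f,S^sf)^{1/2}(f,Sf)^{1/2}.$$
For $f\ge0$ we have $(f,S^sf)\le(f,Sf)$, so Lemma 4.2 gives
$$(f,Sf)\le(f,S^sf)+s(f,S^sSf)\le(1+s)(f,S^sf)^{1/2}(f,Sf)^{1/2}.$$
Hence $(f,S^sf)\ge\frac23(1+s)^{-2}(f,Gf)$.

**Assertion 3.** Let $\bar\chi(m)=\max_x\int\langle\phi_x\phi_y\rangle\,dy$. This is non-increasing in $m$, and $\bar\chi(1)=1$. For any $m$, Griffiths and Assertion 1 give
$$\langle\phi_x\,\phi(1)\rangle\le\langle\phi_xe^{\phi(1)}\rangle\le\bar M(m,1)\,\langle e^{\phi(1)}\rangle\le Ce^{C\mu(X)} .$$
This bounds the susceptibility. Together with Lemma 4.2 it shows that
$$\int_0^s\bar\chi(m+t)\,dt\le\log s+C''\qquad(s\ge1), \tag{5.1}$$
where $C''$ has the dependence allowed for $C'$.

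Let $\phi$ have law (1.2), and let $\mathcal W$ be an independent standard Brownian motion on $L^2(X,\mu)$. Observe $\eta_s=s\phi+\mathcal W_s$. Given the observation up to time $s$, the law of $\phi$ is (1.2) with mass $m+s$ and external field $\eta_s$. By [DSS23], its covariance operator has norm at most $\bar\chi(m+s)$.

For smooth compactly supported $F$, let $v(s)$ be the expected conditional variance of $F(\phi)$. The filtering equation and Cauchy–Schwarz give
$$v'(s)=-\mathbb E\|\operatorname{Cov}_s(F,\phi)\|_2^2\ge-\bar\chi(m+s)\,v(s),$$
where $\operatorname{Cov}_s$ is the conditional covariance. For large $s$, the Hessian of the conditional action is at least $m+s-\max\mathfrak c>0$. The Brascamp–Lieb inequality and (5.1) then give
$$\langle F;F\rangle=v(0)\le e^{C''}s\,v(s)\le\frac{e^{C''}s}{m+s-\max\mathfrak c}\,\big\langle\|\nabla F\|_2^2\big\rangle .$$
Let $s\to\infty$. Since $\langle\|\nabla F\|_2^2\rangle$ is the Dirichlet form of (1.1), the spectral gap is at least $e^{-C''}$. ∎

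*Proof of Theorem 1.2.* Write $u_n(t,f)=\int fu_n(t)\,d\mu_n$. The time reversal of $u_n$ solves (1.1) with another white noise. Subtracting the two equations cancels the drift; this is the Lyons–Zheng decomposition. It expresses $u_n(t,f)-u_n(t',f)$ as a sum of two centred Gaussian variables, each of variance $\frac12|t-t'|\,\|f\|_{L^2(\mu_n)}^2$. Thus, for every $p<\infty$,
$$\|u_n(t,f)-u_n(t',f)\|_{L^p(\mathbb P)}\le C_p|t-t'|^{1/2}\|f\|_{L^2(\mu_n)} .$$
With Theorem 1.1(1) and Kolmogorov's criterion, this gives tightness for each $f$.

The same bounds show that $\sup_{|t|\le T}|u_n(t,f)|$ has $L^p$ norm $O(\|f\|_\infty)$, uniformly in $n$, for $f$ supported in a fixed compact set. Choose a countable subset of $C_c(\mathbb X)$ that approximates every element uniformly, with supports in a common compact set. A diagonal argument on this subset gives joint convergence for all $f$. Property 1 passes to the limit.

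By Theorem 1.1(1), all moments converge, and $\mathbb E\,e^{a\,u(t,f)}\le\exp(C_f(1+|a|^{4/3}))$ for $a\in\mathbb R$. Chebyshev's inequality gives the quartic tail bound.

Suppose that $f\ge0$ and $\int f\,d\mu>0$. There are $c,r\in(0,1)$ and, for large $n$, points $x_n\in X_n$ such that $f\ge c$ on $B(x_n,r)$. Let $\zeta$ be the cutoff from (C) for this ball. On $X_n$,
$$(f,(1-\mathcal L)^{-1}f)\ge\frac{(f,\zeta)^2}{\mathcal E_1(\zeta)}\gtrsim c^2r^wV(x_n,r)\gtrsim c^2r^{w+Q}.$$
By Theorem 1.1(2), the limit has positive variance. A Gaussian variable with positive variance cannot satisfy a quartic tail bound, so Property 2 follows.

If $\mathbb X$ is compact, then $\mu_n(X_n)$ is bounded. So in both cases of Property 3, Theorem 1.1(3) gives a spectral gap $\gamma>0$ independent of $n$. The resulting covariance inequality passes to the limit for bounded continuous functions of finitely many coordinates. It extends to all square integrable functions by density. ∎

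### 5.2 Above Dimension Four

We no longer impose Assumption 2.1.

**Proposition 5.1.** *Let $X_n\subset\mathbb X$ be as in the paragraph preceding Theorem 1.2. Suppose that*
$$\sum_yc_{xy}\le C_0\varepsilon_n^{-w}\mu_n(x),\qquad\max_x\mu_n(x)=o(\varepsilon_n^{2w}).$$
*Take any couplings $\lambda_n>0$, masses and counterterms for which $\max_x\int\langle\phi_x\phi_y\rangle\,dy$ stays bounded. Then every limit of the measures (1.2) is Gaussian.*

*Proof.* Let $f\in C_c(\mathbb X)$ be non-negative, and put $\psi=Sf$. This function is bounded in $L^\infty$ and in $L^2(\mu_n)$, uniformly in $n$. By (3.4) with $F=\phi(f)^3$, the fourth cumulant $U_4$ of $\phi(f)$ satisfies
$$-U_4=3\iint f(x)f(z)\int W^0_{x,z}(d\ell)\,\big(f,(S-S_\ell)f\big)\,dx\,dz .$$
Let $p(v)=\iint f(x)f(z)\,W^0_{x,z}(\ell(v)>0)\,dx\,dz$ be the weight of the paths that visit $v$.

By (3.1) and (3.2), $k_{\ell+\ell'}\le k_{\ell'}$ off the support of $\ell$. So a path avoiding that support has at least as much weight in the environment $\ell$ as in the environment $0$. Hence $(f,(S-S_\ell)f)\le\sum_{v:\ell(v)>0}p(v)$, and
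$$0\le-U_4\le3\sum_vp(v)^2 .$$

A path that visits $v$ either starts there or jumps there from some $y$, which happens at rate $c_{yv}/\mu_n(y)$. The Markov property and $S_\ell\le S$ give
$$p(v)\le\Big(\mu_n(v)f(v)+\sum_yc_{vy}\psi(y)\Big)\psi(v)\le C_f\,\varepsilon_n^{-w}\mu_n(v)\,\psi(v).$$
Therefore $|U_4|\le 3C_f^2\,\varepsilon_n^{-2w}\max_v\mu_n(v)\,\|\psi\|_2^2\to0$.

By Newman's consequence of the Lee–Yang theorem [New75], for $f\ge0$ and $k\ge2$ the cumulant of order $2k$ of $\phi(f)$ is at most $C_k|U_4|^{k/2}$ in absolute value. Odd cumulants vanish. By polarisation and multilinearity, all joint cumulants of order at least three tend to zero, for test functions of either sign. ∎

For $\varepsilon$-nets of a compact quotient of a Carnot group, $w=2$ and $\mu_n(x)\asymp\varepsilon_n^Q$. So Proposition 5.1 applies whenever $Q\ge5$. Among non-abelian Carnot groups, this leaves only the first Heisenberg group.

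## References

[ABF87] M. Aizenman, D. Barsky, R. Fernández. The phase transition in a general class of Ising-type models is sharp. *J. Stat. Phys.* 47 (1987).

[ADC21] M. Aizenman, H. Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. *Ann. of Math.* 194 (2021).

[Aiz82] M. Aizenman. Geometric analysis of $\phi^4$ fields and Ising models. *Comm. Math. Phys.* 86 (1982).

[BB04] M. Barlow, R. Bass. Stability of parabolic Harnack inequalities. *Trans. Amer. Math. Soc.* 356 (2004).

[BD24] R. Bauerschmidt, B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. *Comm. Pure Appl. Math.* 77 (2024).

[BDFT23] I. Bailleul, N. V. Dang, L. Ferdinand, T. D. Tô. $\Phi^4_3$ measures on compact Riemannian 3-manifolds. Preprint, 2023.

[BF84] A. Bovier, G. Felder. Skeleton inequalities and the asymptotic nature of perturbation theory for $\phi^4$-theories in two and three dimensions. *Comm. Math. Phys.* 93 (1984).

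[BFS82] D. Brydges, J. Fröhlich, T. Spencer. The random walk representation of classical spin systems and correlation inequalities. *Comm. Math. Phys.* 83 (1982).

[BFS83] D. Brydges, J. Fröhlich, A. Sokal. A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories. *Comm. Math. Phys.* 91 (1983).

[BHH21] D. Brydges, T. Helmuth, M. Holmes. The continuous-time lace expansion. *Comm. Pure Appl. Math.* 74 (2021).

[BHK18] E. Bolthausen, R. van der Hofstad, G. Kozma. Lace expansion for dummies. *Ann. Inst. Henri Poincaré Probab. Stat.* 54 (2018).

[Bro60] F. Browder. On continuity of fixed points under deformations of continuous mappings. *Summa Brasil. Math.* 4 (1960).

[CE22] Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. *FOCS* (2022).

[CMW23] A. Chandra, A. Moinat, H. Weber. A priori bounds for the $\Phi^4$ equation in the full sub-critical regime. *Arch. Ration. Mech. Anal.* 247 (2023).

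[CSC95] T. Coulhon, L. Saloff-Coste. Variétés riemanniennes isométriques à l'infini. *Rev. Mat. Iberoam.* 11 (1995).

[CY26] H. Chen, Y. Yang. Wick renormalized parabolic stochastic quantization equations on rough metric measure spaces. Preprint, 2026.

[Del99] T. Delmotte. Parabolic Harnack inequality and estimates of Markov chains on graphs. *Rev. Mat. Iberoam.* 15 (1999).

[DGR23] P. Duch, M. Gubinelli, P. Rinaldi. Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime. Preprint, 2023.

[DSS23] J. Ding, J. Song, R. Sun. A new correlation inequality for Ising models with external fields. *Probab. Theory Related Fields* 186 (2023).

[Eyi89] G. Eyink. Quantum field-theory models on fractal spacetime I. *Comm. Math. Phys.* 125 (1989).

[FGW94] B. Franchi, C. Gutiérrez, R. Wheeden. Weighted Sobolev–Poincaré inequalities for Grushin type operators. *Comm. Partial Differential Equations* 19 (1994).

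[FMM26] L. Ferdinand, S. Mackowiak, A. Minguella. Stochastic PDE construction of some non-local or non-translation-invariant Anderson operators in the full subcritical regime. arXiv:2610.05391.

[Frö82] J. Fröhlich. On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions. *Nuclear Phys. B* 200 (1982).

[GH21] M. Gubinelli, M. Hofmanová. A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory. *Comm. Math. Phys.* 384 (2021).

[Hai14] M. Hairer. A theory of regularity structures. *Invent. Math.* 198 (2014).

[HK04] B. Hambly, T. Kumagai. Heat kernel estimates for symmetric random walks on a class of fractal graphs and stability under rough isometries. *Proc. Sympos. Pure Math.* 72 (2004).

[HS22] M. Hairer, R. Steele. The $\Phi^4_3$ measure has sub-Gaussian tails. *J. Stat. Phys.* 186 (2022).

[HS23] M. Hairer, H. Singh. Regularity structures on manifolds and vector bundles. arXiv:2308.05049.

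[Jer86] D. Jerison. The Poincaré inequality for vector fields satisfying Hörmander's condition. *Duke Math. J.* 53 (1986).

[MS23] A. Mayorcas, H. Singh. Singular SPDEs on homogeneous Lie groups. arXiv preprint, 2023.

[New75] C. Newman. Inequalities for Ising models and field theories which obey the Lee–Yang theorem. *Comm. Math. Phys.* 41 (1975).

[NSW85] A. Nagel, E. Stein, S. Wainger. Balls and metrics defined by vector fields I. *Acta Math.* 155 (1985).

[Sak15] A. Sakai. Application of the lace expansion to the $\varphi^4$ model. *Comm. Math. Phys.* 336 (2015).

[SG73] B. Simon, R. Griffiths. The $(\phi^4)_2$ field theory as a classical Ising model. *Comm. Math. Phys.* 33 (1973).

[Tin26] S. Tindel. Singular parabolic Anderson models – from flat space to geometric contexts. arXiv:2611.11431.
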